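# Hard Lefschetz and Hodge–Riemann relations for Hamiltonian GKM manifolds and their symplectic cuts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed Hamiltonian GKM manifold satisfies the hard Lefschetz theorem and the Hodge–Riemann relations. There is no Kähler hypothesis and no restriction on the dimension. The same holds for its generic symplectic cuts, and for every six-dimensional Hamiltonian circle manifold with isolated fixed points. This answers a question of Karshon for these spaces. For GKM manifolds it also answers Tolman's unimodality question and proves the log-concavity conjectured by Ginzburg and Knutson.

## 1. Introduction

Cohomology has real coefficients. Let $(X,\omega)$ be a closed symplectic orbifold of dimension $2d$ with no odd cohomology. It satisfies **hard Lefschetz** (HL) if
$$[\omega]^{d-2k}:H^{2k}(X)\to H^{2d-2k}(X)$$
is bijective for all $2k\le d$. It satisfies the **Hodge–Riemann relations** (HR) if, in addition,
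$$(-1)^k\int_X\alpha^2[\omega]^{d-2k}>0\quad\text{whenever } 0\ne\alpha\in H^{2k}(X),\ \ \alpha[\omega]^{d-2k+1}=0 .$$

Hausmann and Knutson [HK] computed the cohomology rings of Lerman's symplectic cuts [Le]. Cutting and gluing lead out of the Kähler category: Tolman [To] and Woodward [Wo] used them to build Hamiltonian torus manifolds with isolated fixed points and no invariant Kähler structure. Do the resulting rings still behave like those of Kähler manifolds? In 2005 Karshon asked whether every closed Hamiltonian circle manifold with isolated fixed points satisfies HL. Tolman asked whether its even Betti numbers are at least unimodal [BIRS, Problems 4.2 and 4.3].

A **Hamiltonian GKM manifold** is a closed connected symplectic manifold with a Hamiltonian action of a torus $T$ such that the fixed points are isolated and the weights at each fixed point are pairwise linearly independent. Examples include toric manifolds, coadjoint orbits, and the manifolds of Tolman and Woodward. A generic circle in $T$ has isolated fixed points.

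### Previous results

* HL was known in the Kähler case, which includes toric manifolds. For circle actions with isolated fixed points it was known in dimension four, for semifree actions [C1], and for self-indexing moment maps [CK2]. For GKM manifolds, Cho and Kim proved it in dimension six, assuming that the GKM graph is index increasing [CK1].
* Unimodality was known in dimension eight [CK3], for index-increasing moment maps [C2], and, very recently, in dimension ten [C3]. Luo [Lu] had treated GKM manifolds of dimensions eight and ten in general position. Weaker inequalities in higher dimensions are in [C3].
* Ginzburg and Knutson conjectured that Duistermaat–Heckman measures are log-concave. This is false in general [Ka]. It was known in the Kähler case [Gr], in complexity one [CK4], in complexity two when the reduced spaces have $b^+=1$ [Li], and for semifree circle actions with isolated fixed points [C1].

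### New results

**Theorem A.** *Every Hamiltonian GKM manifold satisfies HL and HR.*

We deduce this from a statement about reduced spaces.

**Theorem B.** *Let $M$ be a Hamiltonian GKM manifold of dimension at least four for a two-dimensional torus $T$, with moment map $\mu$. Then $R_a=\mu^{-1}(a)/T$ satisfies HL and HR for every regular value $a$.*

**Corollary C.** *Let $M$ be a Hamiltonian GKM manifold of dimension $2n$.*

1. *The even Betti numbers are unimodal: $b_0\le b_2\le\dots\le b_{2\lfloor n/2\rfloor}$.*
2. *Let $S^1\subset T$ have isolated fixed points. At any regular level of its moment map, the cuts $C_\pm$ and the reduction $C_0$ satisfy HL and HR.*
3. *The Duistermaat–Heckman measure of $M$ is log-concave.*

In dimension six we answer Karshon's question without the GKM hypothesis.

**Theorem D.** *Every closed connected symplectic six-manifold with a Hamiltonian circle action with isolated fixed points satisfies HL and HR.*

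We do not settle Karshon's question for arbitrary circle actions in dimension eight or more.

### Method

Call a point $a\in\mathfrak t^*$ degenerate if HL fails for $R_a$. We extend this notion to singular values and show that the degenerate points form a compact set. Outside a disc containing this set, HR follows by tracking signatures across walls, as in McMullen's proof for simple polytopes [Mc]. Where HR holds, the inverses of the Lefschetz forms satisfy a convexity inequality. It is an elementary version of the curvature computation for Hodge bundles [GS]. Convexity keeps these inverses bounded as one approaches an outermost degenerate point, which is a contradiction.

The only Hodge theory we use is that of toric varieties, which appear as local models.

## 2. A convexity inequality

Let $A=A^0\oplus\dots\oplus A^d$ be a finite-dimensional commutative graded real algebra, possibly zero. Let $\int:A^d\to\mathbb R$ be a linear form making the pairings $A^k\times A^{d-k}\to\mathbb R$ perfect. Throughout the paper,
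$$m=d-2k .$$
For $L\in A^1$ and $2k\le d$, define a symmetric form on $A^k$ by
$$q_k(\alpha,\beta)=\frac{(-1)^k}{m!}\int\alpha\beta L^m .$$
We write $q(\alpha)=q(\alpha,\alpha)$. If $q$ is nondegenerate and $\varphi=q(\gamma,\cdot)$, we write $q^{-1}(\varphi)=q(\gamma)$. Terms involving $q_{-1}$ are zero.

HL says that every $q_k$ is nondegenerate. In that case $A^k=P^k\oplus LA^{k-1}$ is an orthogonal decomposition, where $P^k=\ker L^{m+1}$ is the space of primitive classes. Moreover
$$q_k(L\zeta,L\zeta')=-(m+1)(m+2)\,q_{k-1}(\zeta,\zeta').\tag{1}$$
Let $n_\pm$ denote the positive and negative indices of inertia, and define the **defect**
$$\delta_k=n_-(q_k)-n_+(q_{k-1}).$$
Under HL we have $\delta_k=n_-(q_k|_{P^k})$. So HR is equivalent to HL together with the vanishing of all defects.

**Lemma 1.** *Suppose $(A,L)$ satisfies HR. Let $2k<d$, $\varphi\in(A^k)^*$ and $e\in A^1$. Let $u(t)$ be $q_k^{-1}(\varphi)$ computed with $L+te$ in place of $L$. Then*
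$$u(0)\ge-\frac{q_{k-1}^{-1}(\varphi\circ L)}{(m+1)(m+2)},\qquad u''(0)\ge-\frac m{m+2}\,q_{k-1}^{-1}(\varphi\circ e).$$

*Proof.* Put $N=(m+1)(m+2)$. Write $\varphi=q_k(\gamma,\cdot)$ and $\gamma=\gamma_0+L\zeta$ with $\gamma_0\in P^k$. By (1), $\varphi\circ L=-Nq_{k-1}(\zeta,\cdot)$. Hence
$$u(0)=q_k(\gamma_0)-Nq_{k-1}(\zeta)\ge-q_{k-1}^{-1}(\varphi\circ L)/N .$$

Now let $\gamma$ vary with $t$ so that it always represents $\varphi$. Primes denote derivatives at $t=0$. The class $(L+te)^m\gamma$ is constant, so
$$L^{m-1}(me\gamma+L\gamma')=0.\tag{2}$$
The formula for the derivative of an inverse matrix gives $u''=-q_k''(\gamma)+2q_k(\gamma')$.

If $m=1$, then $q_k''=0$. If $m\ge2$, then $p=e\gamma+L\gamma'/m$ is primitive by (2), and (1) gives
$$-q_k''(\gamma)=q_{k+1}(e\gamma)=q_{k+1}(p)-\frac{m-1}m\,q_k(\gamma').$$
In both cases $u''\ge\frac{m+1}m q_k(\gamma')$.

By (2), $q_k(\gamma',L\beta)=-m\varphi(e\beta)$ for $\beta\in A^{k-1}$. The first inequality, applied to the linear form $q_k(\gamma',\cdot)$, therefore gives
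$$q_k(\gamma')\ge-m^2q_{k-1}^{-1}(\varphi\circ e)/N .$$
The second inequality follows. ∎

## 3. Reduced spaces and walls

In Sections 3–6, $M$ and $T$ are as in Theorem B and $\dim M=2d+4$. The case $d=0$ is trivial, so let $d\ge1$. The action has finite kernel, and after dividing by it we may assume that the action is effective. Our sign convention is that a linear action with weights $w_j$ has moment map $\frac12\sum|v_j|^2w_j$.

Each component of the fixed set of a circle in $T$ contains a $T$-fixed point. By the GKM condition it is a point or a two-sphere. Hence the set $\Gamma\subset\mathfrak t^*$ of critical values is a finite union of segments, the images of these spheres. Each fibre of $\mu$ contains finitely many **critical orbits**, meaning orbits with positive-dimensional stabilizer.

Call $z\in\Gamma$ **ordinary** if it is not the image of a fixed point and all segments through $z$ are parallel. All but finitely many points of $\Gamma$ are ordinary. We make no general position assumption.

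The ring $\mathcal H=H_T^*(M)$ lives in even degrees. Put $\mathcal H^k=H_T^{2k}(M)$. For regular $a$, the Kirwan map $\kappa_a:\mathcal H\to H^*(R_a)$ is surjective [Ki]. It is locally constant in $a$ under the usual identification of nearby reduced spaces. We allow $R_a=\emptyset$.

Let $L_a\in\mathcal H^1$ be the class of the equivariant symplectic form with moment map $\mu-a$. It is affine in $a$, and it restricts to zero on each orbit in $\mu^{-1}(a)$. For regular $a$, the class $\kappa_a(L_a)$ is the reduced symplectic class. For such $a$ and $2k\le d$, put
$$q_k(a)(\alpha,\beta)=\frac{(-1)^k}{m!}\int_{R_a}\kappa_a(\alpha\beta L_a^m),\qquad\alpha,\beta\in\mathcal H^k .$$
This is polynomial in $a$ on each component of $\mathfrak t^*\setminus\Gamma$.

### Notation at an ordinary point

Let $z$ be ordinary. Choose $0\neq\xi\in\mathfrak t$ so that $\Gamma$ is locally the zero set of $t(a)=\langle a-z,\xi\rangle$. The signs $\pm$ will refer to the sides $\pm t>0$.

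Let $O_1,\dots,O_r$ be the critical orbits over $z$. They lie on disjoint spheres fixed by $\exp(\mathbb R\xi)$. Let $\lambda_i$ and $\nu_i$ be the numbers of negative and positive weights of $\xi$ normal to the $i$-th sphere. Then $\lambda_i+\nu_i=d+1$.

Choose $x\in H^2(BT)$ with $L_a|_{O_i}=t(a)x$. Then $H_T^*(O_i)=\mathbb R[x]$, and for $\alpha\in\mathcal H^k$ we write $\alpha|_{O_i}=\alpha(i)x^k$. We use two standard facts.

**Wall crossing** [GK]. There are constants $c_i>0$ such that, for $\gamma\in\mathcal H^d$,
$$\int_{R_+}\kappa_+(\gamma)-\int_{R_-}\kappa_-(\gamma)=\sum_i(-1)^{\lambda_i}c_i\,\gamma(i).$$

**Morse classes** [Ki]. The Morse–Bott function $\langle\mu,\xi\rangle$ is equivariantly perfect. The Thom classes of its negative bundles therefore give classes $\tau_i\in\mathcal H^{\lambda_i}$ with $\kappa_-(\tau_i)=0$ and $\tau_i(j)=\delta_{ij}$.

Let $q_k^\pm$ be the polynomials that give $q_k$ on the two sides. By wall crossing,
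$$q_k^+(a)(\alpha,\beta)-q_k^-(a)(\alpha,\beta)=\frac{t(a)^m}{m!}\sum_i(-1)^{k+\lambda_i}c_i\,\alpha(i)\beta(i).\tag{3}$$
For $2k<d$ this vanishes on the wall. Around a non-ordinary point, the polynomials of consecutive sectors agree on the separating ray, so they all agree at that point. Thus **for $2k<d$, the form $q_k(a)$ extends continuously to all $a\in\mathfrak t^*$.**

## 4. Local structure at a singular value

For any $z\in\mathfrak t^*$, let $X_z$ be $\mu^{-1}(z)$ with its critical orbits removed. Define a graded ideal and its quotient by
$$J_z=\ker\big(\mathcal H\to H_T^*(X_z)\big),\qquad G_z=\mathcal H/J_z .$$
If $z$ is regular, then $J_z=\ker\kappa_z$ and $G_z=H^*(R_z)$.

Let $O$ be a critical orbit over $z$, with stabilizer $K$. By the local normal form, a neighbourhood of $O$ is modelled on $T\times_K(V\times\mathfrak k^0)$, with
$$\mu[g,v,\theta]=z+\Phi(v)+\theta .$$
Here $V$ is a unitary representation of $K$ of complex dimension $d+\dim K$, with quadratic moment map $\Phi$, and we have split $\mathfrak t^*=\mathfrak k^*\oplus\mathfrak k^0$. The weights of $\mathfrak k$ on $V$ are nonzero, and they are pairwise independent if $\dim K=2$. For $b\in\mathfrak k^*$ put
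$$U(b)=\Phi^{-1}(b)/K .$$

Choose disjoint models for the critical orbits over $z$ and a small radius $r_0$. Then choose a much smaller open disc $D=D_z$ centred at $z$. We arrange that $\Gamma\cap D$ is a union of radii whose points other than $z$ are ordinary. Let $N_O$ be the part $|v|<r_0$ of the model lying over $D$, and put
$$U_O(a)=(N_O\cap\mu^{-1}(a))/T .$$
This is the subset $|v|<r_0$ of $U(b)$, where $b=(a-z)|_{\mathfrak k}$.

**Lemma 2.** *If $D$ is small enough, the following hold for $a\in D$.*

1. *$J_a\subset J_z$.*
2. *If $a$ is regular, then $\kappa_a(J_z)$ is the image of $\bigoplus_OH_c^*(U_O(a))\to H^*(R_a)$.*
3. *If $a$ is regular, then $H_c^*(U_O(a))\to H_c^*(U(b))$ is an isomorphism.*

*Proof.* Let $M^\circ=\mu^{-1}(D)\setminus\bigcup N_O$. Along the fibre over $z$, the map $\mu$ is a submersion on $M^\circ$. It is also a submersion on the boundary of $M^\circ$ there, because $\Phi^{-1}(0)$ is a cone. After shrinking $D$, Ehresmann's theorem makes $M^\circ\to D$ an equivariantly trivial fibration.

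Its fibre over $z$ is an equivariant deformation retract of $X_z$. So a class lies in $J_z$ exactly when it vanishes on the fibre over $a$. That fibre is contained in $X_a$, which gives (1). Kirwan surjectivity and the exact sequence for compact supports give (2).

The function $|v|^2$ is proper on $U(b)$. Its critical values are attained at vertices of the polyhedron
$$P(b)=\Big\{s\in\mathbb R_{\ge0}^{\dim V}:\sum s_jw_j=b\Big\},\qquad s_j=|v_j|^2/2 .$$
These vertices tend to $0$ with $b$. Hence the part $|v|\ge r_0$ of $U(b)$ is a product end, or is empty. This gives (3). ∎

### The toric input

We recall the following from toric geometric invariant theory [CLS, Chapter 14]. The space $U(b)$ is the toric variety of $P(b)$. If $b_0\ne0$ and $b$ is a nearby regular value of $\Phi$, there are projective toric morphisms
$$U(b)\xrightarrow{\ \pi\ }U(b_0)\xrightarrow{\ f\ }U(0).$$
Each is an isomorphism over the set of orbits with finite stabilizer. The reduced symplectic class of $U(b)$ is linear in $b$ within a chamber. Its limit as $b\to b_0$ is $\ell=\pi^*\ell_0$, where $\ell_0$ is an $f$-ample real class.

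If $b_0\neq0$ is a critical value, then $\dim K=2$ and $b_0$ is a positive multiple of exactly one weight. There is then exactly one critical orbit over $b_0$. Let $y\in U(b_0)$ be the corresponding point, and put $E=\pi^{-1}(y)$. If $b_0$ is regular, put $E=\emptyset$.

We use the decomposition theorem and the hard Lefschetz theorems in the following form. Intersection complexes are normalized to be the constant sheaf in degree zero on the smooth locus.

> Let $g:X\to Y$ be a projective toric morphism of $d$-dimensional toric varieties which is an isomorphism outside a point $y\in Y$. Then $Rg_*IC_X\cong IC_Y\oplus W^\bullet$, where $W^\bullet$ is a graded vector space supported at $y$. The $m$-th power of a $g$-ample real class induces an isomorphism $W^{d-m}\to W^{d+m}$. Also, HL holds for the intersection cohomology of a projective toric variety with any ample real class.

For rational classes this is in [BBD]. For real classes on toric varieties see [K1, K2].

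**Lemma 3.** *Let $b_0\ne0$ and $2k<d$. The radical of the form $\int\alpha\beta\ell^m$ on $H_c^{2k}(U(b))$ is the image of $H^{2k}(U(b),U(b)\setminus E)$.*

*Proof.* We may assume $U(b)\ne\emptyset$. By Poincaré duality, the radical is the kernel of
$$\ell^m:H_c^{2k}(U(b))\to H^{2d-2k}(U(b)).\tag{4}$$
If $b_0$ is on the boundary of $\Phi(V)$, then $U(b_0)$ is a point, $\ell=0$ and $E=U(b)$, so the claim holds. Otherwise $U(b_0)$ has dimension $d$. We first show that
$$\ell_0^m:IH_c^{2k}(U(b_0))\to IH^{2d-2k}(U(b_0))\tag{5}$$
is an isomorphism.

If the weights lie in a closed half-space, their independence property implies that they lie in an open half-space. Then $U(b_0)$ is projective, and (5) is an isomorphism by HL.

Otherwise $U(0)$ is a $d$-dimensional affine cone, and $f$ is an isomorphism outside its vertex. Write $Rf_*IC=IC_{U(0)}\oplus W^\bullet$. By the cone formula, $IH^j(U(0))=0$ for $j\ge d$ and $IH_c^j(U(0))=0$ for $j\le d$. So (5) is the relative hard Lefschetz isomorphism $W^{d-m}\to W^{d+m}$.

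If $b_0$ is regular, then (4) is (5), and we are done. If it is critical, write $R\pi_*\mathbb R=IC_{U(b_0)}\oplus W_1^\bullet$ with $W_1^\bullet$ supported at $y$. The class $\ell$ comes from $U(b_0)$, so it preserves the summands and kills $W_1^\bullet$. The kernel of (4) is therefore $W_1^{2k}$. The local cohomology of $IC_{U(b_0)}$ at $y$ vanishes in degrees at most $d$. Hence $W_1^{2k}$ is also the image of the cohomology with supports in $E$. ∎

**Lemma 4.** *Let $z\in\mathfrak t^*$ and $2k<d$.*

1. *For $\alpha\in J_z^k$ and $\beta\in\mathcal H^k$, the function $q_k(a)(\alpha,\beta)$ on $D_z$ is positively homogeneous of degree $m$ in $a-z$. In particular, $J_z^k$ lies in the radical of $q_k(z)$.*
2. *For $a\in D_z\setminus\{z\}$, the radical of $q_k(a)|_{J_z^k}$ is exactly $J_a^k$.*

*Proof.* (1) Let $a$ be regular. By Lemma 2, $\kappa_a(\alpha)$ comes from classes compactly supported in the sets $U_O(a)$. The class $L_z$ vanishes on each local model, since the model retracts onto $O$. So in the definition of $q_k(a)(\alpha,\beta)$ we may replace $L_a$ by $L_a-L_z$, which is linear in $a-z$. This proves homogeneity on each sector, and continuity gives the rest.

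(2) Choose a regular value $a'$ very close to $a$. The form $q_k(a)$ factors through $\kappa_{a'}$. By Lemma 2, the space $\bigoplus_OH_c^{2k}(U_O(a'))$ surjects onto $\kappa_{a'}(J_z^k)$. Up to a nonzero constant, $q_k(a)$ pulls back to the orthogonal sum of the forms $\int\alpha\beta\ell^m$, with $b_0=(a-z)|_{\mathfrak k}$ in the summand for $O$. There are three cases.

* The value $b_0$ is regular. Then $N_O$ contains no critical orbit over $a$, and the summand is nondegenerate by Lemma 3.
* The value $b_0$ is critical and nonzero. Then $N_O$ contains one critical orbit $O'$ over $a$, lying on a coordinate axis of $V$. Use the other coordinates as a slice at $O'$. Then $U_{O'}(a')$ is an open disc bundle over the weighted projective space $E$. By Lemma 3, the radical is the image of $H_c^{2k}(U_{O'}(a'))$.
* We have $b_0=0$. Then $\dim K=1$, and $N_O$ contains one critical orbit $O'$ over $a$, with the same slice as $O$. The form is zero. The whole summand is the image of $H_c^{2k}(U_{O'}(a'))$, by Lemma 2(3).

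Every critical orbit over $a$ occurs in this list. By Lemma 2(2), applied at $a$, the radical of $q_k(a)$ on $\kappa_{a'}(J_z^k)$ is therefore $\kappa_{a'}(J_a^k)$. Since $\ker\kappa_{a'}\subset J_a\subset J_z$, the claim follows. ∎

## 5. Continuous families of forms

By Lemma 4(1), for $2k<d$ the form $q_k(z)$ induces a form $\bar q_k(z)$ on $G_z^k$. Call $z$ **nondegenerate** if all these forms are nondegenerate, and **degenerate** otherwise. A regular value $z$ is nondegenerate exactly when $R_z$ satisfies HL.

The spaces $G_a^k$ jump as $a$ varies. To compare the forms near $z$, we move them to the fixed space $G_z^k$. Let $a\in D_z$. By Lemma 4, every element of $G_z^k$ has a representative $\alpha\in\mathcal H^k$ that is $q_k(a)$-orthogonal to $J_z^k$. Define the Schur complement
$$S_k^z(a)([\alpha])=q_k(a)(\alpha).$$
This does not depend on the choice of such a representative, and $S_k^z(z)=\bar q_k(z)$.

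By Lemma 4(2), $\bar q_k(a)$ is the orthogonal sum of $S_k^z(a)$ and a nondegenerate form on $J_z^k/J_a^k$. So $\bar q_k(a)$ is nondegenerate if and only if $S_k^z(a)$ is, and in that case
$$\bar q_k(a)^{-1}(\varphi)=S_k^z(a)^{-1}(\varphi)\qquad\text{for }\varphi\in(G_z^k)^*\subset(G_a^k)^*.\tag{6}$$

**Lemma 5.** *Let $z$ be ordinary.*

1. *For $2k<d$, the family $S_k^z$ is given on the two closed half-discs by polynomials $S^\pm$, and*
$$S^+-S^-=-tB+O(t^2)$$
*for a constant positive semidefinite form $B$. In particular $S_k^z$ is continuous.*
2. *If $z$ is nondegenerate, then each defect $\delta_k(R_a)$, $2k\le d$, takes the same value at all regular $a$ near $z$.*

*Proof.* Fix $k$ with $2k\le d$, and let $J_\pm=\ker\kappa_\pm\subset J_z$. The sets
$$I_+=\{i:\lambda_i\le k\},\qquad I_-=\{i:\nu_i\le k\}$$
are disjoint. For $i\in I_+$ put $\sigma_i=x^{k-\lambda_i}\tau_i\in J_-^k$. Reversing $\xi$ gives classes $\sigma_i\in J_+^k$ for $i\in I_-$. In both cases we normalize so that $\sigma_i(j)=\delta_{ij}$. Put
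$$F=\{\alpha\in\mathcal H^k:\alpha(i)=0\text{ for all }i\in I_+\cup I_-\}.$$
Then $\mathcal H^k=F\oplus\operatorname{span}(\sigma_i)$ and $J_z^k=(F\cap J_z)\oplus\operatorname{span}(\sigma_i)$.

We claim that $F\cap J_z\subset J_+\cap J_-$. Let $\alpha\in F\cap J_z$ and $t(a)>0$. By Lemma 2, $\kappa_+(\alpha)$ comes from classes $\beta_i\in H_c^{2k}(U_{O_i}(a))$. The space $U_{O_i}(a)$ is an open orbifold disc bundle of complex rank $\lambda_i$ over a weighted projective space of dimension $\nu_i-1$. Its Euler class is a nonzero multiple of $x^{\lambda_i}$.

If $k<\lambda_i$, then $\beta_i=0$ by the Thom isomorphism. If $\lambda_i\le k$, then $k\le\nu_i-1$, so the map $H_c^{2k}\to H^{2k}$ of this bundle is injective. It sends $\beta_i$ to $\alpha(i)x^k=0$, so again $\beta_i=0$. Thus $\alpha\in J_+$, and by symmetry $\alpha\in J_-$. This proves the claim.

For $i\in I_-$ we have $q_k^+(a)(\sigma_i,\cdot)=0$. For $i\in I_+$, formula (3) gives
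$$q_k^+(a)(\sigma_i,\beta)=(-1)^{k+\lambda_i}c_i\frac{t^m}{m!}\,\beta(i).\tag{7}$$
So for $q_k^+(a)$ the $\sigma_i$ are mutually orthogonal, and $F$ is orthogonal to $J_z^k$. The same holds for $q_k^-(a)$. For $2k<d$, it follows that $S_k^z(a)$ is induced by $q_k^\pm(a)|_F$.

On $F$, the sum in (3) involves only those $i$ with $\lambda_i,\nu_i\ge k+1$.

* If $m\ge2$, the difference is $O(t^2)$.
* If $m=1$, these $i$ have $\lambda_i=k+1$, and the difference is $-t\sum c_i\alpha(i)\beta(i)$.
* If $m=0$, there are no such $i$, and the difference is zero.

The first two cases prove (1).

Now let $z$ be nondegenerate. For regular $a$ near $z$, the indices of inertia of $q_k(a)|_F$ do not depend on $a$. For $m>0$ this follows from (1), and for $m=0$ from the third case. On the positive side, (7) shows that the classes $\sigma_i$ contribute
$$\#\{i:\lambda_i<k,\ k-\lambda_i\text{ odd}\}$$
to $n_-(q_k)$. The corresponding classes in degree $k-1$ contribute the same number to $n_+(q_{k-1})$. These contributions cancel in $\delta_k$. The same happens on the negative side, with $\nu_i$ in place of $\lambda_i$. This proves (2). ∎

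**Lemma 6.** *For every $z$ and $2k<d$, the family $S_k^z$ is continuous on $D_z$. Consequently the set of nondegenerate points is open.*

*Proof.* Let $a_0\in D_z\setminus\{z\}$. This point is regular or ordinary, so $S_k^{a_0}$ is continuous. For $a$ near $a_0$, the form $S_k^z(a)$ is the Schur complement of $S_k^{a_0}(a)$ with respect to the fixed subspace $J_z^k/J_{a_0}^k$. By Lemma 4(2), $S_k^{a_0}(a_0)$ is nondegenerate on this subspace. Hence $S_k^z$ is continuous at $a_0$.

For continuity at $z$, fix $\alpha\in\mathcal H^k$. For $a\ne z$, choose $\beta(a)\in J_z^k$ such that $\alpha-\beta(a)$ is $q_k(a)$-orthogonal to $J_z^k$. Then
$$S_k^z(a)([\alpha])=q_k(a)(\alpha)-q_k(a)(\beta(a)).$$
By Lemma 4(1), we can take $\beta(a)$ constant along each radius. The last term is then homogeneous of degree $m\ge1$ in $a-z$. It is continuous on the punctured disc, because the other two terms are. So it tends to zero as $a\to z$. ∎

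## 6. Proof of Theorem B

**Step 1.** *Let $\Omega\subset\mathfrak t^*$ be connected, open and unbounded, and suppose that all its points are nondegenerate. Then $R_a$ satisfies HR for every regular $a\in\Omega$.*

Each defect is locally constant on $\Omega\setminus\Gamma$, because HL holds there. By Lemma 5(2), it extends to a locally constant function across the ordinary points. Removing the finitely many non-ordinary points of $\Gamma$ does not disconnect $\Omega$, so the defect is constant. It vanishes far away, where $R_a=\emptyset$.

It therefore suffices to show that the set $Z$ of degenerate points is empty.

**Step 2: an outermost degenerate point.** The set $Z$ is closed by Lemma 6. It lies in $\mu(M)$, since $G_a=0$ elsewhere. Suppose $Z\ne\emptyset$. Translate $\mu$ so that $0\notin\mu(M)$, fix a Euclidean norm, and choose $z\in Z$ of largest norm. Step 1 applies to
$$\Omega=\{a:|a|>|z|\}.$$

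Let $k<d/2$ be the least degree in which $\bar q_k(z)$ is degenerate. Fix $\varphi\in(G_z^k)^*$, and define
$$u(a)=S_k^z(a)^{-1}(\varphi),\qquad a\in D_z\cap\Omega .$$
This function is continuous by Lemma 6. Choose a unit vector $v$ perpendicular to $z$, and let $e=L_{a+v}-L_a\in\mathcal H^1$.

**Step 3: estimates near $z$.** Since $J_z$ is an ideal, $\varphi\circ L_a$ and $\varphi\circ e$ belong to $(G_z^{k-1})^*$. By the minimality of $k$ and Lemma 6, we can shrink $D_z$ so that $S_{k-1}^z(a)^{-1}$ is bounded on it.

Apply Lemma 1 to $H^*(R_a)$ for regular $a\in D_z\cap\Omega$, and use (6) in degrees $k$ and $k-1$. We obtain a constant $C\ge0$ such that
$$u(a)\ge-C,\qquad\partial_v^2u(a)\ge-C\tag{8}$$
at all these points. By continuity, the first inequality holds throughout $D_z\cap\Omega$.

Next let $a_0\in\Gamma\cap D_z\cap\Omega$. This point is ordinary and nondegenerate. By (6), $u(a)=S_k^{a_0}(a)^{-1}(\varphi)$ near $a_0$. By Lemma 5(1), the smooth functions giving $u$ on the two sides of the wall satisfy
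$$u^+-u^-=t\,B(\gamma)+O(t^2),$$
where $\gamma$ represents $\varphi$ with respect to $S^-$. Since $B\ge0$, the derivative of $u$ along any line crossing the wall transversally has a nonnegative jump.

**Step 4: the contradiction.** Fix a small $\rho>0$. For small $\varepsilon>0$, consider the segment
$$a_\varepsilon(s)=(1+\varepsilon)z+sv,\qquad|s|\le\rho .$$
It lies in $D_z\cap\Omega$. Its line misses $z$, so it meets each radius of $\Gamma$ at most once, and transversally. By Step 3, the function $u(a_\varepsilon(s))+Cs^2/2$ is convex. Hence
$$-C\le u((1+\varepsilon)z)\le\frac{u(a_\varepsilon(\rho))+u(a_\varepsilon(-\rho))+C\rho^2}{2}.$$
As $\varepsilon\to0$, the endpoints converge to $z\pm\rho v$, which belong to $D_z\cap\Omega$. So the right side stays bounded.

This holds for every $\varphi$. By polarization, the matrices $S_k^z((1+\varepsilon)z)^{-1}$ stay bounded as $\varepsilon\to0$. By Lemma 6, $S_k^z((1+\varepsilon)z)$ converges to $\bar q_k(z)$. A limit of matrices with bounded inverses is invertible, which contradicts the choice of $k$.

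Hence $Z=\emptyset$, and Step 1 with $\Omega=\mathfrak t^*$ proves Theorem B. ∎

## 7. Proofs of Theorem A and Corollary C

### Theorem A

Let $\dim M=2n$. The case $n\le1$ is trivial, so let $n\ge2$.

Choose a homomorphism $T^2\to T$ under which the weights at each fixed point remain pairwise independent. This is possible because the condition excludes only finitely many proper algebraic subsets of $\operatorname{Hom}(\mathbb R^2,\mathfrak t)$. Every component of $M^{T^2}$ contains a $T$-fixed point, so $M^{T^2}=M^T$. Thus $M$ is GKM for $T^2$. Let $\mu$ be its moment map.

Choose a basis of the character lattice of $T^2$ with neither vector parallel to a weight of $M$. For example, take $(1,N)$ and $(1,N+1)$ with $N$ large. Let $T^2$ rotate the factors of $Y=S^2\times S^2$ through these characters. Then the diagonal action on $M\times Y$ is GKM.

Make the spheres so large that $-\mu(M)$ lies in the interior of the moment polygon of $Y$. Over this interior the action on $Y$ is free, and its moment map has a Lagrangian section $\sigma$. So $0$ is a regular value for $M\times Y$, and
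$$p\longmapsto[p,\sigma(-\mu(p))]$$
is a symplectomorphism from $M$ to the reduction of $M\times Y$ at $0$. Theorem B now applies. ∎

### Corollary C

Part (1) follows from HL.

For (2), we may assume that $n\ge2$ and that the level is $0$. Choose $T^2=S^1\times S^1\to T$ as above, with the given circle as first factor. A generic second factor works, because no weight vanishes on the given circle. For the same reason, no weight is parallel to $(0,1)$.

The space $C_0$ is the reduction at $0$ of $M\times S^2$, where the sphere is large and is rotated through the character $(0,1)$.

Each cut $C_\pm$ is the reduction at $0$ of $M\times\mathbb{CP}^2$. Here the moment polygon of $\mathbb{CP}^2$ is a large triangle with edge directions $(0,1)$, $(1,N)$ and $(1,N+1)$. Its vertical edge is centred at the origin, and it lies on the appropriate side of the vertical axis.

For large $N$ all these products are GKM, so Theorem B applies.

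For (3), write $T=(S^1)^r$ and $\mu=(\mu_1,\dots,\mu_r)$. Fix an integer $N\ge1$ and a number $A>0$. Let $a$ range over the convex set on which $|\mu_i(p)-a_i|<A$ for all $i$ and all $p\in M$. Let $M_a$ be the reduction of $M\times(\mathbb C^{N+1})^{2r}$ by $(S^1)^{2r}$ defined by the equations
$$\tfrac12|v_i|^2=A+(\mu_i-a_i),\qquad\tfrac12|v_i'|^2=A-(\mu_i-a_i).$$
The action on this level set is free, and $M_a$ is a bundle with fibre $M$ over $(\mathbb{CP}^N)^{2r}$.

The manifold $M_a$ is GKM for the product of $T$ and the coordinate torus of $(\mathbb C^{N+1})^{2r}$. Indeed, the fibre weights restrict on $T$ to the weights of $M$, while the base weights vanish on $T$ and are pairwise independent.

By the Duistermaat–Heckman theorem, the symplectic class $L$ of $M_a$ is affine in $a$, and
$$\operatorname{vol}(M_a)=\text{const}\cdot\int_M\prod_i\Big(1-\frac{(\mu_i-a_i)^2}{A^2}\Big)^N\omega^n .$$
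Let $2l=\dim M_a$. By Theorem A in degree two, every $e\in H^2(M_a)$ satisfies
$$\int L^l\int e^2L^{l-2}\le\Big(\int eL^{l-1}\Big)^2 .$$
So $\operatorname{vol}(M_a)$ is log-concave in $a$.

Put $A^2=2\varepsilon N$ and let $N\to\infty$. We find that $\int_Me^{-|\mu-a|^2/2\varepsilon}\omega^n$ is log-concave on $\mathbb R^r$. Thus every Gaussian smoothing of the Duistermaat–Heckman measure is log-concave. Log-concavity passes to the weak limit as $\varepsilon\to0$. ∎

## 8. Proof of Theorem D

Let $f:M\to[t_0,t_1]$ be the moment map, and let $(R_t,\omega_t)$ be the reduced spaces. Choose the generator $x\in H^2(BS^1)$ so that $L_t=L_0+tx$. We omit Kirwan maps from the notation. For $\alpha\in H_{S^1}^{2j}(M)$ and a fixed point $p$, write $\alpha|_p=\alpha_px^j$. Thus $(L_t)_p=t-f(p)$.

By wall crossing and localization, there are constants $c_p$ and $C>0$ such that
$$\int_{R_t}\beta=\sum_{f(p)<t}c_p\beta_p\quad(\deg\beta=4),\qquad\int_M\beta=C\sum_pc_p\beta_p\quad(\deg\beta=6).$$
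Apply the first formula to $\alpha L_t^{2-j}$ and integrate in $t$. For $j\le2$ we get
$$\int_M\frac{\alpha\,\omega^{3-j}}{(3-j)!}=C\int_{t_0}^{t_1}dt\int_{R_t}\frac{\alpha\,\omega_t^{2-j}}{(2-j)!}.\tag{9}$$

Near $t_0$, the space $R_t$ is a weighted projective plane. Each non-extremal fixed point changes it by a weighted blow-up or blow-down, which adds or removes a class of negative square. Hence $b^+(R_t)=1$ for all regular $t\in(t_0,t_1)$.

We must show that $\int_M\alpha^2\omega<0$ for every nonzero $\alpha\in H^2(M)$ with $\int_M\alpha\omega^2=0$. This implies both HL and HR. Lift $\alpha$ to an equivariant class, and put
$$V(t)=\tfrac12\int_{R_t}\omega_t^2,\qquad h(t)=\int_{R_t}\alpha\,\omega_t,\qquad\gamma(t)=\frac1{V(t)}\int_{t_0}^th(s)\,ds .$$
The functions $h$ and $V'$ are continuous and piecewise linear, and they vanish at both endpoints. By (9), $\int_{t_0}^{t_1}h=0$. It follows that $\gamma$ is $C^1$ and is constant near each endpoint.

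Let $\beta_t=\alpha-\gamma(t)x\in H^2(R_t)$. Then $\int\beta_t\omega_t=h-\gamma V'=\gamma'V$. Since $b^+=1$,
$$\int_{R_t}\beta_t^2\le\tfrac12(\gamma')^2V .$$
The function $g=2\gamma h-\gamma^2V'$ is continuous and piecewise smooth, and it vanishes at both endpoints. At regular levels we have $h'=\int\alpha x$ and $V''=\int x^2$. Therefore
$$\int_{R_t}\alpha^2=g'-2(\gamma')^2V+\int_{R_t}\beta_t^2\ \le\ g'-\tfrac32(\gamma')^2V .$$
Integrating and using (9) gives $\int_M\alpha^2\omega\le0$.

Suppose equality holds. Then $\gamma$ is constant, and $\int\beta_t^2=\int\beta_t\omega_t=0$ at every regular level. Since $b^+=1$, this forces $\beta_t=0$.

At each fixed point $p$, two of the three weights have the same sign. So a nearby reduced space contains a weighted projective line on which $x\ne0$ and on which $\beta_t$ restricts to $(\alpha_p-\gamma)x$. Hence $\alpha_p=\gamma$ for all $p$. Restriction to the fixed points is injective [Ki], so $\alpha=\gamma x$. Its image in $H^2(M)$ is zero, a contradiction. ∎
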